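\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\title{The Anderson model in every dimension: eigenvectors modulo $p$ and irreducibility of the characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

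\begin{document}

\begin{abstract}
Add independent random signs to the diagonal of the adjacency matrix of a box or torus of side $L$, in any fixed dimension. We prove that with probability at least $1-\exp(-L^c)$ the characteristic polynomial is irreducible, and its Galois group is alternating or symmetric. The same holds for every nonconstant finitely supported real potential. In particular, at every nonzero disorder strength, the finite-volume Anderson--Bernoulli Hamiltonian typically has simple spectrum and nowhere vanishing eigenfunctions. Irreducibility was previously known for dense matrices and in dimension one. Our main step is an entropy argument showing that solutions of the eigenvalue equation over $\F_p$ equidistribute after $(\log p)^{O(1)}$ layers, even when a layer has $p^{1/3}$ sites. The passage to characteristic zero uses the zero-free half-plane for Dedekind zeta functions of Cureton and Thorner.
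\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A random integer polynomial of large degree is expected to be irreducible unless there is a visible reason for it to factor. For independent coefficients, this was proved for many distributions by Bary-Soroker and Kozma \cite{BK} and by Bary-Soroker, Koukoulopoulos, and Kozma \cite{BKK}. Breuillard and Varj\'u \cite{BV} treated general distributions under the extended Riemann hypothesis (ERH), and Kogler \cite{Kog} recently gave an unconditional proof for $\{0,1\}$-coefficients. The method of \cite{BV} also applies to characteristic polynomials. Under ERH, Eberhard \cite{Ebe} proved irreducibility for matrices with independent entries, and Ferber, Jain, Sah, and Sawhney \cite{FJSS} did so for symmetric $\{\pm1\}$-matrices.

These two results concern mean-field models, in which every entry is random. Bary-Soroker, Garzoni, and Sodin \cite{BGS} asked whether the phenomenon persists with fewer random variables. The standard test case is the Anderson model
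\[(H\psi)(x)=\sum_{y\sim x}\psi(y)+V_x\psi(x),\qquad x\in\{1,\dots,L\}^d,\]
in which only the diagonal entries $V_x$ are random. For $d=1$ and integer potentials, they proved under ERH that with high probability the characteristic polynomial is irreducible, with alternating or symmetric Galois group.

When $d\ge2$ and the potential takes two values, we are not aware of an earlier proof even that the spectrum is typically simple. Simplicity is automatic for $d=1$, and for dense matrices it is a theorem of Tao and Vu \cite{TV}. On higher-dimensional lattices it has been studied in the localized regime, for regular distributions \cite{KM} and for discrete distributions with many values at strong disorder \cite{Imb}. For Bernoulli potentials, controlling the set on which an eigenfunction vanishes or is small is a central difficulty; see \cite{DiS}.

We prove irreducibility in every dimension. A \emph{cylinder of length $L$} is the Cartesian product of a connected graph $G$, its \emph{cross-section}, with a path or cycle on $L$ vertices. The $L$ copies of $G$ are its \emph{layers}. A random symmetric matrix is an \emph{$\alpha$-Anderson matrix} on a graph if
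\begin{itemize}
\item its off-diagonal entries are deterministic, and are nonzero exactly on the edges, and
\item its diagonal entries are independent, and each has two distinct atoms of mass at least $\alpha$.
\end{itemize}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Fix a finite set $\mc A\subseteq\mathbb R$ and $\alpha>0$, and let $L$ be sufficiently large. Consider a cylinder of length $L$, with $N$ vertices, whose cross-section has at most $\exp(L^c)$ vertices and maximum degree at most $L^c$. Let $H$ be an $\alpha$-Anderson matrix on it with entries in $\mc A\cup\{0\}$. Then, with probability at least $1-\exp(-L^c)$, the polynomial $\varphi(t)=\det(tI-H)$ is irreducible over $\Q(\mc A)$ and has Galois group $\Alt(N)$ or $\Sym(N)$.
\end{theorem}

\begin{remark}
In place of ERH we use the theorem of Cureton and Thorner \cite{CT} that all Dedekind zeta functions have a common zero-free half-plane (Theorem~\ref{thm:QRH}). It is a recent preprint, which we use as a black box, and only in Appendix~\ref{sec:nt}. Its statement follows from ERH, so without it Theorem~\ref{thm:main} holds under the hypothesis of \cite{FJSS}.
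\end{remark}

\begin{remark}
The theorem covers boxes and tori in each dimension, with Dirichlet, Neumann, or periodic boundary conditions. By conditioning, it also covers a random symmetric sign matrix in which only the diagonal and the edges of a grid are retained.

The failure probability cannot be exponentially small in $N$. If the potential on $\{1,\dots,L\}^2$ equals $a$ at every point $(j,j)$, then $\sum_j(-1)^j\delta_{(j,j)}$ is an eigenvector with eigenvalue $a$. For random signs this has probability $2^{1-L}$. We have not optimized $c$. As in \cite{BV,Ebe,BGS}, our method does not exclude the alternating group.
\end{remark}

Since $\mc A$ is an arbitrary finite set of reals, the following consequences hold at every nonzero disorder strength, and for the entire spectrum.

\begin{corollary}\label{cor:spectral}
On the event in Theorem~\ref{thm:main}, the eigenvalues $\theta_1,\dots,\theta_N$ of $H$ are distinct, and a relation $\sum_jc_j\theta_j\in\Q(\mc A)$ with $c_j\in\Q$ forces $c_1=\dots=c_N$. Moreover, every square minor of the matrix of eigenvectors is nonzero. In particular, no eigenvector has a zero coordinate.
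\end{corollary}

The link between Galois groups and minors is due to Emmrich; see \cite[Section~1.2]{BGS}.

Following \cite{BV}, we deduce Theorem~\ref{thm:main} from a count of eigenvalues modulo large primes, in which the leading constant must be exactly right. In \cite{FJSS} this count is obtained by exposing a full row of fresh random entries, and no such row is available here. In \cite{BGS} it comes from the equidistribution of a product of transfer matrices in $\mathrm{PSL}_2(\F_p)$. The analogous statement on a box is false for $d\ge2$. If a layer has $W\ge L$ sites, the product lies in $\mathrm{Sp}_{2W}(\F_p)$, a group with about $p^{2W^2+W}$ elements, but for a Bernoulli potential it takes at most $2^{LW}$ values.

We therefore follow individual solutions of the eigenvalue equation. Even for these, the usual argument from a uniform spectral gap would require about $W\log p$ layers, which is more than the box has. A second difficulty is that the potential has no effect where the solution vanishes. Our main technical result overcomes both problems, and it does not involve zeta functions.

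\begin{theorem}\label{thm:modp}
There is an absolute constant $C_0$ with the following property. Fix $k\ge1$ and $\alpha>0$, and let $p$ be a sufficiently large prime. Let $H$ be an $\alpha$-Anderson matrix over $\F_p$ on a cylinder of length $L\ge(\log p)^{C_0}$, whose cross-section has at most $p^{1/3}$ vertices and maximum degree at most $\log p$. Then for all distinct $\lambda_1,\dots,\lambda_k\in\F_p$,
\[\E\prod_{i=1}^k\big(|\ker(H-\lambda_iI)|-1\big)=1+O(p^{-1/2}).\]
\end{theorem}

The starting point is that the potentials in two consecutive layers act on solutions through a \emph{product} of copies of $\SL_2(\F_p)$, one for each site of the cross-section. Entropy inequalities for such actions tensorize with no loss in the number of factors. We use this to bound both the non-uniformity of a random solution and the entropy of its zero set by the entropy produced in four layers. Together with the fact that boundary conditions define isotropic subspaces, this yields a quantity which decays at a rate independent of the width.

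\subsection{Organization}
Section~\ref{sec:structure} develops the entropy inequalities and proves the structure theorem, Proposition~\ref{prop:structure}. Section~\ref{sec:modp} derives Theorem~\ref{thm:modp} from it. Theorem~\ref{thm:main} and Corollary~\ref{cor:spectral} are deduced in Appendix~\ref{sec:nt}. Appendix~\ref{sec:generation} proves an elementary statement about bounded generation which is used in Section~\ref{sec:structure}.

\section{Structure Theorem for Almost-Invariant Measures}\label{sec:structure}

We write $\Ent$ for Shannon entropy, $\KL$ for relative entropy, and $h(\nu,\pi)=\|\sqrt\nu-\sqrt\pi\|_2$ for Hellinger distance. Recall that $h^2\le\KL$ and that both $h^2$ and $\KL$ are jointly convex.

\begin{definition}
Let a finite group $\Gamma$ act on a finite set, and let $\nu$ be a probability measure on that set. Put $\Gamma\nu=|\Gamma|^{-1}\sum_{\gamma\in\Gamma}\gamma\nu$. The \emph{defect} of $\nu$ is
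\[d_\Gamma(\nu)=\KL(\nu\,\|\,\Gamma\nu)=\Ent(\Gamma\nu)-\Ent(\nu).\]
The defect of a random variable is that of its law.
\end{definition}

The two expressions agree because $\Gamma\nu$ is constant on orbits. The second shows that the defect increases with the group, and the first shows that it is convex in $\nu$. Hence, if $\Gamma$ and $\Gamma'$ commute elementwise,
\begin{equation}\label{eq:convex}
d_\Gamma(\Gamma'\nu)\le d_\Gamma(\nu).
\end{equation}
For commuting groups $\Gamma_1,\dots,\Gamma_n$, write $\Gamma_{<j}=\Gamma_1\cdots\Gamma_{j-1}$. Telescoping gives
\begin{equation}\label{eq:chain}
d_{\Gamma_1\cdots\Gamma_n}(\nu)=\sum_jd_{\Gamma_j}(\Gamma_{<j}\nu)\le\sum_jd_{\Gamma_j}(\nu).
\end{equation}
Finally, the variational formula for relative entropy gives, for every real function $F$,
\begin{equation}\label{eq:gibbs}
\E_\nu F\le d_\Gamma(\nu)+\log\E_{\Gamma\nu}e^F.
\end{equation}

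The next two lemmas are versions of familiar tools: the bound for a logarithmic Sobolev constant in terms of diameter (cf.~\cite{DSC}), and the tensorization of two-block entropy inequalities (cf.~\cite{CP}).

\begin{lemma}\label{lem:diameter}
If every element of $\Gamma$ is a product of at most $\ell$ elements of $\Sigma\cup\Sigma^{-1}$, then
\[d_\Gamma(\nu)\le O(\ell^2\log(2|\Gamma|))\max_{\sigma\in\Sigma}h(\nu,\sigma\nu)^2.\]
\end{lemma}
\begin{proof}
For $0\le t\le|\Gamma|$ we have $t\log t-t+1\le O(\log(2|\Gamma|))(\sqrt t-1)^2$. Since $\nu\le|\Gamma|\cdot\Gamma\nu$ pointwise, it follows that $d_\Gamma(\nu)\le O(\log(2|\Gamma|))h(\nu,\Gamma\nu)^2$. By convexity and the triangle inequality,
\[h(\nu,\Gamma\nu)\le\max_{\gamma\in\Gamma}h(\nu,\gamma\nu)\le\ell\max_{\sigma\in\Sigma}h(\nu,\sigma\nu).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:two-groups}
Let $\Gamma_1,\dots,\Gamma_n$ be commuting groups of order at most $Q$. Suppose that $A_j,A_j'\le\Gamma_j$, and that every element of $\Gamma_j$ is a product of at most $\ell$ elements of $A_j\cup A_j'$. Then
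\[d_{\Gamma_1\cdots\Gamma_n}(\nu)\le O(\ell^2\log(2Q))\big(d_{A_1\cdots A_n}(\nu)+d_{A_1'\cdots A_n'}(\nu)\big).\]
\end{lemma}
\begin{proof}
For any probability measure $\pi$ and $a\in A_j$ we have $h(\pi,a\pi)\le2h(\pi,A_j\pi)\le2d_{A_j}(\pi)^{1/2}$, and likewise for $A_j'$. So Lemma~\ref{lem:diameter} gives
\[d_{\Gamma_j}(\pi)\le O(\ell^2\log(2Q))\big(d_{A_j}(\pi)+d_{A_j'}(\pi)\big).\]
Take $\pi=\Gamma_{<j}\nu$. Since $\pi=\Gamma_{<j}A_{<j}\nu$, inequality \eqref{eq:convex} gives $d_{A_j}(\pi)\le d_{A_j}(A_{<j}\nu)$, and likewise for $A_j'$. Now sum over $j$ and use the identity in \eqref{eq:chain} three times.
\end{proof}

For the rest of this section and the next, $k$ and $\alpha$ are fixed and $p$ is sufficiently large in terms of them. We write $a\lesssim b$ if $a\le(\log p)^Cb$ for an absolute constant $C$. Factors depending on $k$ and $\alpha$ are thus absorbed.

Fix a graph, not necessarily connected, with vertex set $B$. Assume that $|B|\le2p^{1/3}$ and that the maximum degree is at most $\log p$. Let $R$ be the ring $\F_p^k$, with $\F_p$ embedded diagonally. A \emph{state} is an element $X=(q,r)$ of $\Omega=R^B\times R^B$, which carries the symplectic form
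\[\omega((q,r),(q',r'))=q\cdot r'-r\cdot q'.\]
We write $X_x=(q_x,r_x)\in R^2$ for $x\in B$, and use a superscript $i\in[k]$ for the $i$th coordinate of $R$. The \emph{zero set} of $X$ is
\[z(X)=\{(i,x):X^i_x=(0,0)\}.\]
A state is \emph{admissible} if no $X^i$ vanishes identically on a connected component of the graph.

For a symmetric $B\times B$ matrix $J$ over $R$, define the symplectic maps
\[U^+(J)(q,r)=(q+Jr,r),\qquad U^-(J)(q,r)=(q,r+Jq).\]
Let $S_x\le\widehat S_x$ be the groups $\SL_2(\F_p)\le\SL_2(R)$ acting on $X_x$ alone. Put $S=\prod_xS_x$ and $\widehat S=\prod_x\widehat S_x$. Two states lie in the same $\widehat S$-orbit exactly when they have the same zero set.

Call a measure \emph{$\alpha$-product} if it is a product of probability measures on $\F_p$, each having two distinct atoms of mass at least $\alpha$. Given a reference measure $\mu$, a random variable $\xi$ in its support, and another random variable $Y$, put
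\[D(\xi\mid Y)=-\E\log\mu(\xi)-\Ent(\xi\mid Y).\]
This is the relative entropy of the law of $(\xi,Y)$ with respect to the product of $\mu$ and the law of $Y$. It is nonnegative, and it increases when we condition on more.

\begin{lemma}\label{lem:noise}
Let $\mu$ be an $\alpha$-product reference measure on pairs $\xi=(V,V')$ of diagonal $B\times B$ matrices over $\F_p$. Let $\xi\in\operatorname{supp}\mu$ and $Y\in\Omega$ have any joint law, and put $X=U^+(V')U^-(V)Y$. Then
\[d_S(Y)+d_S(X)\lesssim D(\xi\mid Y)+D(\xi\mid X).\]
\end{lemma}
\begin{proof}
We first prove the analogous statement for one site $x$. Here $\xi\in\F_p^2$ and $X=g_\xi Y$, where
\[g_{(a,b)}=\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\a&1\end{pmatrix}\in S_x.\]
Let $\nu,\nu'$ be the laws of $Y,X$, let $\pi_v(y)=\PP[\xi=v,Y=y]$, and put $\kappa=D(\xi\mid Y)+D(\xi\mid X)$. Since $h^2\le\KL$, for every $v$ we have
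\[\|\sqrt{\pi_v}-\sqrt{\mu(v)\nu}\|_2^2\le\kappa,\qquad\|\sqrt{g_v\pi_v}-\sqrt{\mu(v)\nu'}\|_2^2\le\kappa.\]
Hence $h(g_v\nu,\nu')\le2\sqrt\kappa/\alpha$ for all $v$ in some $2\times2$ grid. For $v,w$ in this grid, it follows that
\[h(g_w^{-1}g_v\nu,\nu)\le4\sqrt\kappa/\alpha,\qquad h(g_wg_v^{-1}\nu',\nu')\le4\sqrt\kappa/\alpha.\]
Each of the sets $\{g_w^{-1}g_v\}$ and $\{g_wg_v^{-1}\}$ contains two nontrivial unipotent elements with different fixed lines, and so generates $\SL_2(\F_p)$. By Helfgott's theorem \cite{Hel}, this group has diameter $(\log p)^{O(1)}$ with respect to every generating set. Lemma~\ref{lem:diameter} now gives $d_{S_x}(Y)+d_{S_x}(X)\lesssim\kappa$.

In general, number the sites $1,\dots,|B|$ and let $\xi_j\in\F_p^2$ be the part of $\xi$ at site $j$. Put $Z_0=Y$ and $Z_j=g_{\xi_j}Z_{j-1}$, with $g_{\xi_j}\in S_j$, so that $Z_{|B|}=X$. The states $Y$ and $Z_{j-1}$ lie in the same $S_{<j}$-orbit, so their laws have the same $S_{<j}$-average. By \eqref{eq:chain} and \eqref{eq:convex}, $d_S(Y)\le\sum_jd_{S_j}(Z_{j-1})$. Taking the sites in the reverse order gives $d_S(X)\le\sum_jd_{S_j}(Z_j)$. Therefore
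\begin{align*}
d_S(Y)+d_S(X)&\lesssim\sum_j\big(D(\xi_j\mid Z_{j-1})+D(\xi_j\mid Z_j)\big)\\
&\le\sum_j\big(D(\xi_j\mid Y,\xi_{<j})+D(\xi_j\mid X,\xi_{>j})\big).
\end{align*}
Since $\mu$ is a product measure, the last sum equals $D(\xi\mid Y)+D(\xi\mid X)$.
\end{proof}

The group $S$ preserves zero sets, and it acts in the same way on all $k$ coordinates. To remove these limitations we bring in the potential of a third layer.

\begin{definition}
A \emph{coupling matrix} is a symmetric $B\times B$ matrix $J$ over $R$ with two properties. Its off-diagonal entries lie in $\F_p$ and are nonzero exactly on the edges of the graph. Each of its diagonal entries has $k$ distinct coordinates.
\end{definition}

Fix a coupling matrix $J$, with off-diagonal part $A$. Put
\[M_x=\{U^+(-J)\,U^-(a\delta_x\delta_x^T)\,U^+(J):a\in\F_p\},\qquad M=\prod_xM_x,\qquad\Gamma_x=\langle S_x,M_x\rangle.\]
Let $e_x=(\delta_x,0)$, $f_x=(0,\delta_x)$, and $n_x=(-A\delta_x,0)$. For $u\in Re_x\oplus Rf_x$ define
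\[E_x(u)X=X+\omega(X,u)n_x+\omega(X,n_x)u.\]
Since $\omega(X,n_x)=(Ar)_x$, this map adds $(Ar)_xu$ to $X_x$. The only other coordinates it changes are the $q_y$ with $y\sim x$. We prove the following in Appendix~\ref{sec:generation}.

\begin{proposition}\label{prop:generation}
The group $\Gamma_x$ has order at most $p^{6k}$, and contains $\widehat S_x$ and all the maps $E_x(u)$. Each of its elements is a product of $O_k(1)$ elements of $S_x\cup M_x$. If $x$ and $y$ are distinct and nonadjacent, then $\Gamma_x$ and $\Gamma_y$ commute.
\end{proposition}

We come to the structure theorem. It says that an admissible state which is almost invariant under both $S$ and $M$ has a zero set of small entropy, and is almost uniform given that zero set. The essential point is that the factor in front of the defects does not grow with $|B|$.

\begin{proposition}\label{prop:structure}
Every random admissible state $X$ satisfies
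\[\Ent(z(X))+d_{\widehat S}(X)\lesssim d_S(X)+d_M(X)+|B|/p.\]
\end{proposition}
\begin{proof}
Let $\nu$ be the law of $X$ and put $\kappa=d_S(X)+d_M(X)$. Greedily partition $B$ into at most $(\log p)^2+1$ classes, so that distinct vertices in a class are at distance at least $3$. For a class $C$, let $\Gamma_C=\prod_{x\in C}\Gamma_x$. Lemma~\ref{lem:two-groups} and Proposition~\ref{prop:generation} give $d_{\Gamma_C}(X)\lesssim\kappa$. As $\prod_{x\in C}\widehat S_x\le\Gamma_C$, inequality \eqref{eq:chain} then gives
\begin{equation}\label{eq:full-defect}
d_{\widehat S}(X)\le\sum_Cd_{\Gamma_C}(X)\lesssim\kappa.
\end{equation}

It remains to bound the entropy of the zero set. Call $(i,x,y)$ a \emph{boundary triple} if $x\sim y$, $X_x^i=0$, and $X_y^i\ne0$. For such a triple, the pair $(i,x)$ is of one of the following types:
\begin{enumerate}
\item $(Ar^i)_x=0$, and $X^i$ is nonzero at some neighbor of $x$;
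\item $(Ar^i)_x\ne0$ and $X_x^i=0$.
\end{enumerate}
Let $F_{1,C}$ and $F_{2,C}$ count the pairs of each type with $x\in C$.

Under $\widehat S\nu$, conditionally on the zero set, the nonzero $X^i_y$ are independent and uniform in $\F_p^2\setminus\{0\}$. So each pair has type (1) with conditional probability at most $p/(p^2-1)\le2/p$. These events are conditionally independent for $(i,x)\in[k]\times C$, because vertices of $C$ have disjoint neighborhoods. By \eqref{eq:gibbs},
\[\E_\nu F_{1,C}\le d_{\widehat S}(X)+4k|C|/p.\]

The measure $\Gamma_C\nu$ is unchanged if we apply $\prod_{x\in C}E_x(u_x)$ with independent uniform $u_x$. For $x\in C$, this map preserves $(Ar)_x$ and adds $(Ar)_xu_x$ to $X_x$. Starting from any fixed state, the resulting vectors $X_x^i$ with $x\in C$ and $(Ar^i)_x\ne0$ are therefore independent and uniform in $\F_p^2$. By \eqref{eq:gibbs} again,
\[\E_\nu F_{2,C}\le d_{\Gamma_C}(X)+2k|C|/p^2.\]

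Each pair lies in at most $\log p$ boundary triples. Summing over classes, we see that the expected number $b$ of boundary triples satisfies $b\lesssim\kappa+|B|/p$.

The boundary triples determine $z(X)$. Indeed, fix $i$ and a connected component. If the component contains a boundary triple, then the triples identify one zero of $X^i$ and all edges across which vanishing changes. If it contains none, then by admissibility $X^i$ has no zero there. An event of probability $t$ has entropy at most $t\log(e/t)\le t\log p+1/p$. By subadditivity,
\[\Ent(z(X))\le b\log p+k|B|(\log p)/p\lesssim\kappa+|B|/p.\]
Together with \eqref{eq:full-defect}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:modp}}\label{sec:modp}

We keep the notation of Section~\ref{sec:structure}. The theorem will follow from an $\ell^2$ estimate for the evolution of an isotropic subspace.

\begin{lemma}\label{lem:flat}
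There is an absolute constant $C_1$ such that the following holds for $m\ge(\log p)^{C_1}$. Let $J_1,\dots,J_{2m}$ be coupling matrices, and let $V_1,\dots,V_{2m}$ be random diagonal matrices over $\F_p$ whose joint law $\mu$ is $\alpha$-product. Put
\[T=U^+(J_{2m}+V_{2m})U^-(J_{2m-1}+V_{2m-1})\cdots U^+(J_2+V_2)U^-(J_1+V_1).\]
Let $\Lambda^1,\dots,\Lambda^k\subseteq\F_p^B\times\F_p^B$ be isotropic subspaces, and let $\Lambda^*$ be the set of admissible states in $\Lambda^1\times\dots\times\Lambda^k$. Then
\[\sum_{X\in\Omega}\PP[X\in T\Lambda^*]^2\le1+p^{-1/2}.\]
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:modp}]
Split the layers into two intervals of nearly equal length, with vertex sets $\mc I$ and $\mc I'$. Let $B$ be the set of edges between them. It is naturally one copy of the cross-section in the case of a path, and two disjoint copies in the case of a cycle. We give it this graph structure.

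The \emph{data} of a function are its $2|B|$ values at the endpoints of these edges. Let $\Lambda_{\mc I}(\lambda)$ be the space of data of functions, defined on $\mc I$ and its neighbors, which satisfy $(H-\lambda I)\psi=0$ at every vertex of $\mc I$. A solution is determined by its values on two consecutive layers. Hence $\dim\Lambda_{\mc I}(\lambda)=|B|$, and taking data identifies $\ker(H-\lambda I)$ with $\Lambda_{\mc I}(\lambda)\cap\Lambda_{\mc I'}(\lambda)$. Put
\[f(X)=\PP\big[X^i\in\Lambda_{\mc I}(\lambda_i)\setminus\{0\}\text{ for all }i\in[k]\big],\]
and define $f'$ in the same way using $\mc I'$. The diagonal entries in the two halves are independent, so
\begin{equation}\label{eq:inner}
\E\prod_{i=1}^k\big(|\ker(H-\lambda_iI)|-1\big)=\langle f,f'\rangle.
\end{equation}

We claim that $\|f\|_2^2\le1+p^{-1/2}$. Let $m=\lfloor L/10\rfloor$. Label layers $0,1,\dots,2m+1$ so that layer $2m$ is the last layer of $\mc I$ and layer $2m+1$ is the first layer of $\mc I'$. For a cycle, do this at both ends of $\mc I$. In both cases the vertices with a given label form a copy of $B$. Let $\mc I_0$ be $\mc I$ with layers $1,\dots,2m$ removed. By convexity, we may condition on the diagonal entries in $\mc I_0$.

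Choose an invertible diagonal matrix $\Delta$, equal to $1$ outside layers $1,\dots,2m+1$, such that $\Delta H\Delta$ has weight $1$ on all edges between layers $t$ and $t+1$, for $0\le t\le2m$. Replacing $H-\lambda_iI$ by $\Delta(H-\lambda_iI)\Delta$ rescales the data and does not change $\|f\|_2$. We now regard a $k$-tuple of solutions as one $R$-valued function, with restriction $\psi_t$ to layer $t$. The equations on layers $1,\dots,2m$ take the form
\[\psi_{t+1}+\psi_{t-1}=(-1)^t(J_t+V_t)\psi_t.\]
The diagonal entries of $J_t$ are nonzero scalar multiples of $(\lambda_1,\dots,\lambda_k)$, and those of $V_t$ are nonzero scalar multiples of the diagonal entries of $H$. So $J_t$ and $V_t$ are as in Lemma~\ref{lem:flat}. Setting $(q_s,r_s)=(-1)^s(\psi_{2s+1},\psi_{2s})$ turns the equations into
\[(q_s,r_s)=U^+(J_{2s}+V_{2s})U^-(J_{2s-1}+V_{2s-1})(q_{s-1},r_{s-1}).\]

The equations on $\mc I_0$ confine $(q_0^i,r_0^i)$ to a fixed subspace $\Lambda^i$. If $\psi,\psi'$ both solve these equations for $\lambda_i$, then pairing each equation with the other solution and using symmetry gives Green's identity $\psi_1\cdot\psi_0'-\psi_0\cdot\psi_1'=0$. Thus $\Lambda^i$ is isotropic. A solution which vanishes on two consecutive copies of the cross-section vanishes identically, so a nonzero element of $\Lambda^i$ is nonzero on each component of $B$. Lemma~\ref{lem:flat} therefore proves the claim, with $C_0=C_1+1$. The same bound holds for $f'$.

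Let $Q=p^{k|B|}$. The functions $f,f'$ are defined on $Q^2$ points, and each has sum $(p^{|B|}-1)^k=Q(1+O(k/p))$. Hence
\[\|f-Q^{-1}\|_2^2=\|f\|_2^2-2\|f\|_1/Q+1=O(p^{-1/2}),\]
and likewise for $f'$. By Cauchy--Schwarz,
\[\langle f,f'\rangle=\langle f-Q^{-1},f'-Q^{-1}\rangle+(\|f\|_1+\|f'\|_1)/Q-1=1+O(p^{-1/2}).\]
In view of \eqref{eq:inner}, this is the theorem.
\end{proof}

It remains to prove the lemma. We use a change of measure to turn the norm into an entropy, in the spirit of the entropic formulation of hypercontractive and Brascamp--Lieb inequalities \cite{CC}.

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Put $\xi_s=(V_{2s-1},V_{2s})$. For $Y_1\in U^-(J_1)\Lambda^*$, define a trajectory by
\[X_s=U^+(V_{2s})U^-(V_{2s-1})Y_s,\qquad Y_{s+1}=U^-(J_{2s+1})U^+(J_{2s})X_s,\]
and set $X_0=Y_1$. All these maps are symplectic and act separately on the connected components. In particular, all these states are admissible.

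Let $f(X)$ be the probability under $\mu$ that some trajectory has $X_m=X$. Since $U^+(J_{2m})$ permutes $\Omega$, the sum in the lemma equals $Z=\sum_Xf(X)^2$. We may assume that $Z>0$.

\textbf{Step 1: A monotone quantity.} Give the pair $(Y_1,\xi)$ probability $\mu(\xi)f(X_m)/Z$. Under this law, $X_m$ has distribution $f^2/Z$. All entropies and expectations below refer to this law, and we also write $\mu$ for the marginals of $\mu$. For $0\le s\le m$ define
\[F_s=\Ent(X_s,\xi_{\le s})+\E\log\mu(\xi_{\le s}),\qquad\Phi_s=2F_s-\Ent(X_s).\]
The pairs $(X_m,\xi)$ and $(Y_1,\xi)$ determine each other. So $F_m=\log Z-\E\log f(X_m)$, while $\Ent(X_m)=\log Z-2\E\log f(X_m)$. Therefore
\begin{equation}\label{eq:ends}
\Phi_m=\log Z,\qquad\Phi_0=\Ent(Y_1)\le k|B|\log p.
\end{equation}

The states $X_{s-1}$ and $Y_s$ determine each other, and given $\xi_s$ so do $Y_s$ and $X_s$. It follows that
\begin{align*}
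F_{s-1}-F_s&=D(\xi_s\mid Y_s,\xi_{<s})\ge D(\xi_s\mid Y_s),\\
\Ent(X_s)-\Ent(X_{s-1})&=D(\xi_s\mid X_s)-D(\xi_s\mid Y_s).
\end{align*}
Adding twice the first line to the second gives
\begin{equation}\label{eq:drop}
\Phi_{s-1}-\Phi_s\ge D(\xi_s\mid Y_s)+D(\xi_s\mid X_s)\ge0.
\end{equation}

\textbf{Step 2: An upper bound from isotropy.} Let $z_s=z(X_s)$. Let $a_s^i$ be the number of sites at which $X_s^i$ is nonzero, and put $a_s=\sum_ia_s^i$. Given $\xi_{\le s}$, the vector $X_s^i$ lies in a known isotropic subspace. Given $z_s$, it lies in a known symplectic subspace of dimension $2a_s^i$. The intersection of the two has dimension at most $a_s^i$. Since $\Ent(\xi_{\le s})+\E\log\mu(\xi_{\le s})\le0$, we get
\[F_s\le\Ent(X_s\mid\xi_{\le s})\le\Ent(z_s)+\E a_s\cdot\log p.\]
On the other hand, the description of the $\widehat S$-orbits gives
\[\Ent(X_s)=\Ent(z_s)+\E a_s\cdot\log(p^2-1)-d_{\widehat S}(X_s).\]
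The terms involving $a_s$ almost cancel in $\Phi_s$, and we obtain
\begin{equation}\label{eq:upper}
\Phi_s\le\Ent(z_s)+d_{\widehat S}(X_s)+2k|B|/p^2.
\end{equation}

\textbf{Step 3: Exponential decay.} Let $1\le s<m$, and define $M$ using the coupling matrix $J_{2s}$. The maps $U^-(\cdot)$ commute with one another. So the map sending $X_s$ to $Y_{s+1}$ conjugates $M$ to the group of all $U^-(V)$ with $V$ diagonal over $\F_p$, which lies in $S$. Hence $d_M(X_s)\le d_S(Y_{s+1})$. By Lemma~\ref{lem:noise} and \eqref{eq:drop},
\[d_S(X_s)+d_M(X_s)\lesssim\Phi_{s-1}-\Phi_{s+1}.\]
Combine this with \eqref{eq:upper} and Proposition~\ref{prop:structure}, and recall that $|B|/p\le2p^{-2/3}$. With $\varepsilon=p^{-3/5}$ and some $K=(\log p)^{O(1)}$, we find that
\[\Phi_{s+1}\le\Phi_s\le K(\Phi_{s-1}-\Phi_{s+1})+\varepsilon.\]
Thus $\Phi_{s+1}-\varepsilon\le\frac K{K+1}(\Phi_{s-1}-\varepsilon)$. Iterating, and using \eqref{eq:ends} and \eqref{eq:drop}, we conclude that
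\[\log Z\le\varepsilon+\Big(\frac K{K+1}\Big)^{\lfloor m/2\rfloor}k|B|\log p\le2\varepsilon\]
if $C_1$ is large enough. Hence $Z\le1+p^{-1/2}$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:main}}\label{sec:nt}

We count Galois orbits by averaging over primes. This is the method of Breuillard and Varj\'u \cite{BV}, which was applied to matrices in \cite{Ebe,FJSS,BGS}. The analytic input is the following extension of \cite{OAI} to all number fields; see also \cite{Liu}.

\begin{theorem}[{\cite[Theorem~1.1]{CT}}]\label{thm:QRH}
There is an absolute constant $\delta>0$ such that, for every number field $K$, the Dedekind zeta function $\zeta_K(s)$ has no zeros with $\Re s>1-\delta$.
\end{theorem}

We may assume that $\delta\le1/3$. Fix a smooth function $w\ge0$ supported in $[1,2]$ with integral $1$. Let $\rho_K(p)$ be the number of ring homomorphisms $\mc O_K\to\F_p$, which is the number of prime ideals of norm $p$. We need the following standard consequence of Theorem~\ref{thm:QRH} (cf.~\cite{BV,FSW}).

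\begin{proposition}\label{prop:PIT}
If $K$ has degree $n$ and discriminant $D_K$, then for $x\ge2$,
\[\sum_p\rho_K(p)w(p/x)\log p=x+O\big(x^{1-\delta}(n+\log|D_K|)\big).\]
\end{proposition}
\begin{proof}
By the explicit formula \cite[Chapter~5]{IK}, the corresponding sum over all powers of prime ideals equals $x-\sum_s\widetilde w(s)x^s+O(n+\log|D_K|)$. Here $s$ runs over the nontrivial zeros, and the Mellin transform $\widetilde w$ decays rapidly in the critical strip. There are $O(\log|D_K|+n\log(|t|+2))$ zeros with $|\Im s-t|\le1$, and each has $|x^s|\le x^{1-\delta}$. Ideals whose norm is not prime contribute $O(n\sqrt x\log x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first reduce to algebraic entries. Let $\mc R$ be the integral closure in $\Q(\mc A)$ of the $\Q$-algebra generated by $\mc A$ and the inverses of all nonzero differences of elements of $\mc A\cup\{0\}$. This is a finitely generated $\Q$-subalgebra of $\mathbb R$. By Tarski's transfer principle, it has a homomorphism $\pi$ onto a real number field $F$, and $\pi$ is injective on $\mc A\cup\{0\}$. If $\pi\varphi$ is separable, then so is $\varphi$, and the Galois group of $\pi\varphi$ over $F$ embeds as a permutation group in that of $\varphi$ over $\Q(\mc A)$ \cite[Chapter~VII, \S2]{Lang}. After clearing denominators, it therefore suffices to prove the conclusion over a fixed real number field $F$ with $\mc A\subseteq\mc O_F$. Implied constants may now depend on $F$, $\mc A$, and $\alpha$.

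Take $k=6$. For $j\le5$, two copies of a vertex of the cross-section which are $j$ layers apart are joined by a unique shortest path. So $I,H,\dots,H^5$ are linearly independent. As $H$ is diagonalizable, it has at least six distinct eigenvalues.

Consider the orbits $O$ of the Galois group on ordered $k$-tuples of distinct eigenvalues. Give $O$ weight $m_O=2$ if its tuples contain a multiple eigenvalue, and weight $m_O=1$ otherwise. Then $\mc N=\sum_Om_O$ is a positive integer. If $\mc N=1$, then $\varphi$ is separable and its Galois group is $6$-transitive. In that case $\varphi$ is irreducible, and the group contains $\Alt(N)$ by the classification of finite simple groups \cite{Cam}. So it suffices to show that
\begin{equation}\label{eq:goal}
\E\mc N\le1+\exp(-L^c).
\end{equation}

Choose a tuple $(\theta_1,\dots,\theta_k)$ in each orbit, and put $K_O=F(\theta_1,\dots,\theta_k)$. The algebra $\mc K=\prod_OK_O$ has dimension $n\le[F:\Q]N^k$ over $\Q$. We view each $\theta_i$ as an integral element of $\mc K$; all its complex conjugates are $O(N)$. Fix an integral generator $\eta$ of $F$.

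The $n$ homomorphisms $\mc K\to\mathbb C$ take distinct values on $(\eta,\theta_1,\dots,\theta_k)$. A product of $\binom n2$ nonzero linear forms cannot vanish on all of $[n^2]^{k+1}$. Hence there are integers $c_i\in[n^2]$ for which $\beta=c_0\eta+\sum_ic_i\theta_i$ has $n$ distinct conjugates. The integer
\[\mc D=\operatorname{disc}(\mathbb Z[\beta])\cdot\operatorname{Norm}_{\mc K/\Q}\Big(\prod_{i<j}(\theta_i-\theta_j)\Big)\]
is nonzero, is divisible by every $D_{K_O}$, and satisfies $\log|\mc D|\le N^{O(1)}$.

For a homomorphism $\iota:\mc O_F\to\F_p$, put
\[\mc S(\iota)=\sum_{\substack{\lambda_1,\dots,\lambda_k\in\F_p\\\text{distinct}}}\ \prod_{i=1}^k\frac{|\ker(\iota H-\lambda_iI)|-1}{p-1}.\]
Suppose that $p\nmid\mc D$. A homomorphism $\prod_O\mc O_{K_O}\to\F_p$ is then determined by the image of $\beta$. So it is determined by its restriction $\iota$ to $\mc O_F$ together with the images $\lambda_i$ of the $\theta_i$, and these images are distinct. Rank cannot increase under reduction, so $\dim\ker(\iota H-\lambda_iI)$ is at least the multiplicity of the eigenvalue $\theta_i$. Consequently
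\[\sum_Om_O\rho_{K_O}(p)\le\sum_{\iota:\mc O_F\to\F_p}\mc S(\iota).\]
At most $N^{O(1)}$ primes divide $\mc D$, and for those the left side is at most $2n$. Proposition~\ref{prop:PIT} now gives the deterministic inequality
\begin{equation}\label{eq:orbits}
\mc Nx\le\sum_pw(p/x)\log p\sum_{\iota:\mc O_F\to\F_p}\mc S(\iota)+N^{O(1)}x^{1-\delta}.
\end{equation}

Take $x=\frac12\exp(L^{1/C_0})$ and $c=1/(2C_0)$. For large $L$ and $p\in[x,2x]$, every $\iota$ is injective on $\mc A\cup\{0\}$, and $\iota H$ satisfies the hypotheses of Theorem~\ref{thm:modp}. Thus $\E\mc S(\iota)=1+O(p^{-1/2})$. Taking expectations in \eqref{eq:orbits} and applying Proposition~\ref{prop:PIT} to $F$, we get $\E\mc N\le1+N^{O(1)}x^{-\delta}$. Since $N\le L\exp(L^c)$ and $x=\frac12\exp(L^{2c})$, this implies \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
Put $F=\Q(\mc A)$. The eigenvalues are distinct by irreducibility. The vectors $(c_j)\in\Q^N$ with $\sum_jc_j\theta_j\in F$ form an $\Alt(N)$-invariant subspace. This subspace contains the constants, and it is proper because $\theta_1\notin F$. The quotient of $\Q^N$ by the constants is irreducible, so the subspace contains nothing else.

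Choose a vector $v(t)\in F[t]^N$ such that $v(\theta_1)$ is an eigenvector for $\theta_1$. Then the $v(\theta_j)$ form an eigenbasis. Fix $j$ rows of the matrix with these columns. The Galois group permutes the $j\times j$ minors in these rows transitively, up to sign. They are not all zero, since the matrix is invertible. Hence none is zero.
\end{proof}

\section{Proof of Proposition \ref{prop:generation}}\label{sec:generation}

For $a\in R$, let $u(a)$ and $\ell(a)$ be the upper and lower unitriangular $2\times2$ matrices with off-diagonal entry $a$. The next lemma is a bounded-length form of the fact, observed in \cite[Section~3]{BGS}, that three consecutive sites suffice to separate distinct energies.

\begin{lemma}\label{lem:sl2}
Let $p>5$, and let $\tau\in R$ have distinct coordinates. Every element of $\SL_2(R)$ is a product of $O_k(1)$ elements of $\SL_2(\F_p)\cup u(\tau)\ell(\F_p)u(-\tau)$.
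\end{lemma}
\begin{proof}
We may assume that $k\ge2$. Call an element \emph{short} if it is such a product. Every element of $\SL_2(\F_p)$ is a product of at most four unitriangular matrices, so all of $u(\tau)\SL_2(\F_p)u(-\tau)$ is short. With $b=\operatorname{diag}(2,1/2)$, it follows that $u(\tau)bu(-\tau)b^{-1}=u(-3\tau)$ is short. Hence so is $u(3(\tau^j-\tau))$, which is trivial in coordinate $j$ and noncentral in all the others.

Fix $i$, and suppose that $g,g'$ are short and noncentral in coordinate $i$. Since $\mathrm{PSL}_2(\F_p)$ is simple and nonabelian, the commutator of $g$ with some $\SL_2(\F_p)$-conjugate of $g'$ is noncentral in coordinate $i$. This commutator is trivial in every coordinate where $g$ or $g'$ is. Iterating gives a short element which is noncentral in coordinate $i$ and trivial elsewhere.

It remains to check that, for noncentral $g\in\SL_2(\F_p)$, every element of $\SL_2(\F_p)$ is a product of $O(1)$ conjugates of $g^{\pm1}$. Choose $v$ with $v,gv$ linearly independent, and let $b'$ act on these two vectors by $2$ and $1/2$. The commutator $g^{-1}b'^{-1}gb'$ sends $v$ to $4v$. As $4^2-1\ne0$, its commutators with the unipotent elements fixing $v$ give all such elements. Their conjugates include all unitriangular matrices.
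\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generation}]
For $v\in\Omega$ and $a\in R$, let $t_v(a)X=X+a\,\omega(X,v)v$. Put $\tau=-J_{xx}$ and $w=\tau e_x+f_x$. We have $U^-(a\delta_x\delta_x^T)=t_{f_x}(a)$ and $U^+(-J)f_x=w+n_x$. Hence
\[M_x=\{t_{w+n_x}(a):a\in\F_p\}.\]
So $\Gamma_x$ is generated by maps $t_v(a)$ with $v$ in the span of $e_x,f_x,n_x$. For distinct nonadjacent vertices these spans are $\omega$-orthogonal, which proves the last assertion.

We now drop the subscript $x$ from $e,f,n,E$. The vector $n$ is orthogonal to $e$ and $f$. Direct multiplication shows that for $g\in\widehat S_x$ and $v,v'\in Re\oplus Rf$,
\[gE(v)g^{-1}=E(gv),\qquad E(v)E(v')=E(v+v')\,t_n(\omega(v',v)),\qquad t_{w+n}(a)=t_w(a)E(aw)t_n(a),\]
and that the maps $t_n(a)$ commute with $\widehat S_x$ and with all $E(v)$. Thus
\[\mc J=\{gE(v)t_n(a):g\in\widehat S_x,\ v\in Re\oplus Rf,\ a\in R\}\]
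is a group of order at most $p^{6k}$ containing $\Gamma_x$. Now call an element \emph{short} if it is a product of $O_k(1)$ elements of $S_x\cup M_x$. It suffices to show that all of $\mc J$ is short.

Let $\sigma=-I\in S_x$. For $a\in\F_p$ we have $t_{w+n}(a)\,\sigma\,t_{w+n}(-a)\,\sigma=E(2aw)$. So $E(aw)$ and $t_w(a)t_n(a)$ are short for all $a\in\F_p$. Since $t_w(a)=u(\tau)\ell(a)u(-\tau)$ in $\widehat S_x$, Lemma~\ref{lem:sl2} shows that every $g\in\widehat S_x$ is short up to a central factor $t_n(a)$.

Conjugating $E(w)$ by these elements, we find that $E(v)$ is short whenever all $k$ coordinates $v^i\in\F_p^2$ are nonzero. For $a\in R$, the commutator of $E(e)$ and $E(e+af)$ is $t_n(-2a)$. Hence every $t_n(a)$ is short, and so is every $g\in\widehat S_x$. Finally, every $v$ is a sum of two vectors with all coordinates nonzero, so every $E(v)$ is short.
\end{proof}

\end{document}
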